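\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\le{\leqslant}
\def\ge{\geqslant}
\def\eps{\varepsilon}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\N{\mathbb N}
\def\E{\mathbb E}
\def\cR{\mathcal R}
\def\cN{\mathcal N}
\def\cE{\mathcal E}
\def\dimH{\dim_{\mathrm H}}
\def\bH{\overline H}
\def\bI{\overline I}

\begin{document}
\title[Common denominators in Cantor sets]{Fractions with a common denominator in missing-digit Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{diophantine approximation, fractals, entropy, Freiman--Ruzsa theorem}

\begin{abstract}
For every proper missing-digit set, we find the exact growth exponent of the second and all higher moments of the number of reduced fractions with a given denominator in the set. This is the analogue, for tuples of fractions sharing a denominator, of a conjecture of Broderick, Fishman and Reich. We deduce the critical exponent and the Hausdorff dimension for the corresponding problem of simultaneous intrinsic approximation. No hypothesis on the base, the digits or the dimension is needed.

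The main tool is a polynomial Freiman--Ruzsa theorem for measures that are invariant under multiplication by an integer. It holds in finite abelian groups of arbitrarily large torsion.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the way in which the rational points of a missing-digit set are shared out among denominators. Fix an integer $b\ge3$ and a set $D\subset\{0,\ldots,b-1\}$ with $2\le\#D\le b-1$. The associated \emph{proper missing-digit set} is
\[
K=\Big\{\sum_{n\ge1}d_nb^{-n}:d_n\in D\Big\}.
\]
Its Hausdorff dimension is $\kappa=\log\#D/\log b$. Its \emph{natural measure} is obtained by choosing the digits independently and uniformly from $D$.

The main results are Theorems \ref{th:moments}, \ref{th:structure} and \ref{th:intrinsic}. They rest on an inverse theorem in additive combinatorics, which is stated in \S\ref{sc:entropy}.

\subsection*{Notation}
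We write $f\ll g$ or $f=O(g)$ if $|f|$ is at most a constant multiple of $g$. The constant may depend on $K$, and on $\eps$ and $s$ where these occur. We put $e(x)=e^{2\pi ix}$, and write $\dimH$ for Hausdorff dimension.

\subsection{Counting fractions with a given denominator}
Define
\[
\cR_K(q)=\#\{a\in\Z:\gcd(a,q)=1,\ a/q\in K\},
\qquad
\cN_K(T)=\sum_{q\le T}\cR_K(q).
\]
Broderick, Fishman and Reich \cite{BFR} proposed the following for the middle-third set. For the general case, see \cite{RSTW} and \cite[Conjecture 1.1]{CVY}.

\begin{conj}\label{cj:BFR}
For every $\eps>0$, we have $\cN_K(T)\ll T^{\kappa+\eps}$.
\end{conj}

The set $K$ is covered by $(\#D)^n$ intervals of length $b^{-n}$. Hence
\begin{equation}\label{eq:sep}
\#S\ll\delta^{-\kappa}\qquad\text{if $S\subset K$ is $\delta$-separated and $0<\delta\le1$.}
\end{equation}
This gives $\cR_K(q)\ll q^\kappa$ and $\cN_K(T)\ll T^{2\kappa}$, see \cite{Sch}. Consequently
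\begin{equation}\label{eq:trivial}
\sum_{q\le T}\cR_K(q)^d\ll T^{(d+1)\kappa}\qquad(d\in\N).
\end{equation}
The left-hand side counts the points of $K^d$ whose coordinates have the same reduced denominator $q\le T$.

Chow, Varj\'u and Yu \cite{CVY} saved a power of $T$ in \eqref{eq:trivial} for $d=1$, when the natural measure has Fourier $\ell^1$ dimension greater than $1/2$. Chow and Yu \cite{CY} did the same in higher dimensions, under a similar hypothesis. Daviaud \cite{Dav} used Bourgain's exponential sum estimates to treat denominators with a bounded number of distinct prime factors.

Conjecture \ref{cj:BFR} predicts that the true exponent in \eqref{eq:trivial} is $d\kappa$, the dimension of $K^d$. We prove this for every $d\ge2$.

\begin{thm}[Main Theorem 1]\label{th:moments}
Let $K$ be a proper missing-digit set of dimension $\kappa$. For every real $s\ge2$ and every $\eps>0$, we have
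\[
T^{s\kappa}\ll\sum_{q\le T}\cR_K(q)^s\ll T^{s\kappa+\eps}
\]
for all large $T$.
\end{thm}

By H\"older's inequality, it follows that
\[
\sum_{q\le T}\cR_{K_1}(q)\cdots\cR_{K_d}(q)\ll T^{\kappa_1+\cdots+\kappa_d+\eps}
\]
for any $d\ge2$ proper missing-digit sets of dimensions $\kappa_1,\ldots,\kappa_d$, in any bases.

Theorem \ref{th:moments} comes from a statement about each individual denominator. It says that an abundance of fractions is always accounted for by a divisor taken from a very short list.

\begin{thm}[Main Theorem 2]\label{th:structure}
Let $K$ be a proper missing-digit set of dimension $\kappa$, and let $\eps>0$. For each $T\ge2$, there is a set $\cE\subset\N$ with $\#\cE\ll T^\eps$ such that every $q\le T$ has a divisor $r\in\cE$ with
\[
\#(K\cap q^{-1}\Z)\ll T^\eps r^\kappa.
\]
\end{thm}

The integers $b^n$ and $b^n-1$ are the model elements of $\cE$.

\begin{remark}
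Both theorems fail over function fields. In $\mathbb F_2((1/t))$, take the base $t^2$ and the digits $\{0,1\}$, so that $\kappa=1/2$. The resulting set contains $a(t^2)/q(t^2)$ whenever $\deg a<\deg q$, and the exponent in \eqref{eq:trivial} is attained. A proof must therefore distinguish $\Z$ from $\mathbb F_2[t]$. Ours does so through the fact that a positive integer $n$ is a sum of $O(\log 2n)$ powers of $b$.
\end{remark}

\subsection{Intrinsic approximation}
For $d\in\N$ and $\alpha\ge1$, let $W^*_{K,d}(\alpha)$ consist of those $x\in K^d$ for which the system
\[
|x_i-a_i/q|<q^{-\alpha},\qquad a_i/q\in K,\qquad\gcd(a_i,q)=1\qquad(1\le i\le d)
\]
is soluble for infinitely many $q\in\N$. The coprimality condition is the one used in the higher-dimensional Duffin--Schaeffer problem \cite{PV}.

Equip $K^d$ with the product of the natural measures. Kleinbock, Lindenstrauss and Weiss \cite{KLW} showed that $W^*_{K,d}(\alpha)$ is null for $\alpha>1+1/d$. Under the Fourier hypotheses mentioned above, this threshold was lowered in \cite{CVY,CY}. Those results do not need the coprimality condition, and the threshold conjectured there is $\alpha=1$. With the coprimality condition, we reach this value for all $d\ge2$.

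\begin{thm}[Main Theorem 3]\label{th:intrinsic}
Let $K$ be a proper missing-digit set of dimension $\kappa$, and let $d\ge2$. Then
\[
\dimH W^*_{K,d}(\alpha)=\frac{d\kappa}{\alpha}\qquad(\alpha\ge1).
\]
In particular, $W^*_{K,d}(\alpha)$ is null for every $\alpha>1$.
\end{thm}

\begin{remark}
We do not prove Conjecture \ref{cj:BFR} itself, which is the case $s=1$ of Theorem \ref{th:moments}. For that sum, Theorem \ref{th:structure} gives only $O(T^{1+\eps})$, because it says nothing about how many denominators carry just $T^{o(1)}$ fractions. For the same reason, we have not removed the coprimality condition from Theorem \ref{th:intrinsic}.
\end{remark}

\subsection{Organisation of the paper}
In \S\ref{sc:entropy}, we state the inverse theorem and collect some entropy inequalities. In \S\ref{sc:rationals}, we derive the three main theorems from the inverse theorem. The inverse theorem is proved in \S\ref{sc:pfr}.

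\section{Entropy doubling and applications}\label{sc:entropy}

We write $H$ for Shannon entropy and $I$ for mutual information. Let $G$ be a finite abelian group. The \emph{doubling} of a $G$-valued random variable $X$ is
\[
\sigma(X)=H(X+X')-H(X),
\]
where $X'$ is an independent copy of $X$.

\begin{thm}\label{th:pfr}
For every integer $b\ge2$, there is a constant $C_b$ with the following property. Let $G$ be a finite abelian group of order coprime to $b$. Let $X$ be a $G$-valued random variable such that $bX$ has the same law as $X$. Then there is a subgroup $V\le G$ such that
\[
H(X\bmod V)\le C_b\,\sigma(X),\qquad\log\#V\le H(X)+C_b\,\sigma(X).
\]
\end{thm}

For example, if $p\nmid b$ is prime and $A\subset\mathbb F_p$ is a non-empty set with $bA=A$, then $\#(A+A)\ge\#A\cdot\min(\#A,\,p/\#A)^{1/C_b}$.

In groups of bounded torsion, the same conclusion holds without any invariance. This is Marton's conjecture, proved by Gowers, Green, Manners and Tao \cite{GGMT1,GGMT2}. In a large cyclic group, the example of an interval shows that invariance cannot be dropped. For general groups, Raghavan \cite{Rag} obtains a convex progression in place of $V$, with a loss of the shape $\sigma^{1+\eps}$. We need a subgroup, and a loss linear in $\sigma$, because our $\sigma$ will be a small constant multiple of $\log\#G$.

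Here is how Theorem \ref{th:pfr} leads to Theorem \ref{th:structure}. We add independent random elements of $K\cap q^{-1}\Z$, modulo $1$, until the entropy almost stops growing. The sum then nearly fills a subgroup $r^{-1}\Z/\Z$. Since $K$ has a gap, we can show that a large part of a coset of this subgroup has biased digits. By Fourier duality, $r$ divides an unusually large proportion of the short signed sums of powers of $b$. The divisor bound allows very few such $r$.

Several of these steps have antecedents. Lindenstrauss, Meiri and Peres \cite{LMP} studied the entropy of convolutions of invariant measures on the circle. The persistence of bias under addition is central to the work of Bourgain, Glibichuk and Konyagin \cite{BGK}. The use of the divisor bound to average over moduli follows \cite[\S3]{CVY}.

\subsection{Entropy inequalities}
The \emph{Ruzsa distance} between the laws of $X$ and $Y$ is
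\[
\rho(X,Y)=H(X'-Y')-\tfrac12H(X)-\tfrac12H(Y),
\]
where $X',Y'$ are independent copies of $X,Y$. We use the following standard facts, see \cite{Tao} and \cite{GGMT1}.
\begin{enumerate}[(E1)]
\item For any $X,Y$, we have $H(X+Y)\ge H(X\mid Y)=H(X)-I(X;Y)$.
\item If $X,Y,Z$ are independent, then
\[
H(X+Y+Z)+H(Y)\le H(X+Y)+H(Y+Z).
\]
\item The function $\rho$ is non-negative and symmetric, and it satisfies the triangle inequality. If $\rho(X,X)=0$, then $X$ is uniform on a coset of a subgroup.
\end{enumerate}

The first lemma is a variant of (E2) that allows dependence.

\begin{lem}\label{lm:absorb}
Let $\mathbf Y=(Y_1,\ldots,Y_t)$ and $\mathbf Z=(Z_1,\ldots,Z_t)$ be tuples of $G$-valued random variables. Put $\Delta=H(\mathbf Y)+\sum_sH(Z_s)-H(\mathbf Y,\mathbf Z)$. Then
\[
H\Big(\sum_s(Y_s+Z_s)\Big)\le H\Big(\sum_sZ_s\Big)+\sum_s\big(H(Y_s+Z_s)-H(Z_s)\big)+\Delta.
\]
\end{lem}

\begin{proof}
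Let $W$ be the sum on the left. Then $H(W\mid\mathbf Y)\le H(\sum_sZ_s)$, and
\[
I(W;\mathbf Y)\le I(\mathbf Y+\mathbf Z;\mathbf Y)\le\sum_sH(Y_s+Z_s)-H(\mathbf Z\mid\mathbf Y).
\]
Add these two inequalities.
\end{proof}

The second is the entropic Balog--Szemer\'edi--Gowers lemma of \cite{Tao} and \cite[Lemma A.2]{GGMT1}. We recall its short proof.

\begin{lem}\label{lm:bsg}
Let $A,B$ be $G$-valued random variables, and put $L=A+B$. The expected doubling of the conditional law of $A$ given $L$ is at most
\[
3I(A;B)+2H(L)-H(A)-H(B).
\]
\end{lem}

\begin{proof}
Let $(A_1,B_1)$ and $(A_2,B_2)$ be copies of $(A,B)$ that are conditionally independent given $L$. The variable $U=A_1-B_2=A_2-B_1$ is a function of $(A_1,B_2)$, and also of $(A_2,B_1)$. By submodularity,
\[
H(U)+H(A_1,B_1,A_2,B_2)\le2H(A)+2H(B).
\]
The second term is $2H(A,B)-H(L)$, so $H(U)\le H(L)+2I(A;B)$. The expected doubling is $H(A_1+A_2\mid L)-H(A\mid L)$. To finish, use $A_1+A_2=U+L$ and $H(A\mid L)=H(A,B)-H(L)$.
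\end{proof}

\section{Rationals with a given denominator}\label{sc:rationals}

In this section, we prove the main theorems assuming Theorem \ref{th:pfr}.

\subsection{From the structure theorem to counting}\label{sc:count}

\begin{proof}[Proof of Theorem \ref{th:moments}, assuming Theorem \ref{th:structure}]
For each $q\le T$, let $r(q)\in\cE$ be a divisor provided by Theorem \ref{th:structure}. Distinct fractions with denominators $rm,rm'\le T$ differ by at least $1/(rmm')\ge r/T^2$. By \eqref{eq:sep},
\[
\sum_{\substack{q\le T\\r(q)=r}}\cR_K(q)^2
\ll T^\eps r^\kappa\sum_{\substack{q\le T\\r\mid q}}\cR_K(q)
\ll T^\eps r^\kappa\Big(\frac{T^2}{r}\Big)^\kappa=T^{2\kappa+\eps}.
\]
Summing over $r\in\cE$ gives the upper bound for $s=2$, as $\eps$ is arbitrary. The case $s>2$ follows because $\cR_K(q)\ll T^\kappa$.

For the lower bound, take distinct $d_0,d_1\in D$, and put
\[
z=\frac{d_0}{b-1}+\frac{d_1-d_0}{b^k}\in K.
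\]
Fix $k$ so large that the reduced denominator $q_*$ of $z$ is divisible by every prime factor of $b$. Let $A$ run over the $(\#D)^n$ integers $\sum_{j<n}a_jb^j$ with all $a_j\in D$. The numbers
\begin{equation}\label{eq:points}
(A+z)/b^n
\end{equation}
are distinct elements of $K$. The integer $(A+z)q_*$ is coprime to $q_*$, and hence to $b$, so they all have reduced denominator $q_*b^n$. Thus $\cR_K(q_*b^n)\ge b^{n\kappa}$. Take the largest $n$ with $q_*b^n\le T$.
\end{proof}

\subsection{From counting to intrinsic approximation}

\begin{proof}[Proof of Theorem \ref{th:intrinsic}, assuming Theorem \ref{th:moments}]
If $t>d\kappa/\alpha$, then the series $\sum_q\cR_K(q)^dq^{-\alpha t}$ converges, by Theorem \ref{th:moments} and a dyadic decomposition. Covering $W^*_{K,d}(\alpha)$ by the cubes that define it gives the upper bound for its dimension. The natural measure on $K^d$ is Ahlfors regular of dimension $d\kappa$, so sets of smaller dimension are null.

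For the lower bound, we use the mass transference principle \cite[Theorem 3]{BV}, in the following form. Suppose that $x_i\in K^d$, that $r_i\to0$, and that $\limsup B(x_i,r_i^{t/(d\kappa)})$ has full measure in $K^d$, where $0<t<d\kappa$. Then $\limsup B(x_i,r_i)$ has dimension at least $t$.

For each $n$, take the balls of radius $(q_*b^n)^{-\alpha}$, in the maximum norm, whose centres have all their coordinates of the form \eqref{eq:points}. If $t<d\kappa/\alpha$ and $n$ is large, then the enlarged balls have radius greater than $b^{-n}$, so they cover $K^d$. Hence $\dimH W^*_{K,d}(\alpha)\ge t$.
\end{proof}

\subsection{From small doubling to the structure theorem}

We now regard $K$ as a closed proper subset of $\R/\Z$, so that $bK\subset K$. Write
\[
K(q)=K\cap(q^{-1}\Z/\Z),\qquad\phi_M(y)=\frac1M\sum_{n=0}^{M-1}e(b^ny).
\]
A sum of elements of $K$ need not have biased digits. However, the bias can always be recovered by inserting bounded non-zero coefficients.

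\begin{lem}\label{lm:bias}
There are $F\in\N$ and $c\in(0,1]$, depending only on $K$, with the following property. For all $M,N\in\N$ and $x_1,\ldots,x_N\in K$, there are integers $h_i$ with $1\le|h_i|\le F$ and
\[
|\phi_M(h_1x_1+\cdots+h_Nx_N)|\ge c^N.
\]
\end{lem}

\begin{proof}
There is a continuous real function of mean zero that is at least $2$ on $K$. A suitable Fej\'er mean of it is a real trigonometric polynomial $f$, of degree $F$ say, with $\hat f(0)=0$ and $f\ge1$ on $K$. Then
\[
1\le\frac1M\sum_{n=0}^{M-1}\prod_{i=1}^Nf(b^nx_i)
=\sum_{h_1,\ldots,h_N}\hat f(h_1)\cdots\hat f(h_N)\,\phi_M\Big(\sum_ih_ix_i\Big).
\]
We may therefore take $c^{-1}=\sum_h|\hat f(h)|$.
\end{proof}

These coefficients depend on the points, and we must show that this does not destroy entropy. Let $\xi_1,\ldots,\xi_N$ be independent, identically distributed elements of a finite cyclic group. Let $h_1,\ldots,h_N$ be random integers with $1\le|h_i|\le F$, which may depend on the $\xi_i$ in any way. For $1\le|h|\le F$, put
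\[
\xi_i^h=\begin{cases}\xi_i&\text{if }h_i=h,\\0&\text{otherwise.}\end{cases}
\]
We call random variables \emph{separate} if they are functions of pairwise disjoint subfamilies of $(\xi_i^h)_{i,h}$.

\begin{lem}\label{lm:separate}
If $U_1,\ldots,U_t$ are separate, then
\[
H(U_1)+\cdots+H(U_t)\le H(U_1,\ldots,U_t)+2FN\log(2F).
\]
In particular, if $U_1,U_2$ are separate and take values in an abelian group, then
\begin{equation}\label{eq:mono}
H(U_1)\le H(U_1+U_2)+O_{F,N}(1).
\end{equation}
\end{lem}

\begin{proof}
We have $\sum_sH(U_s)-H(U_1,\ldots,U_t)=\sum_sI(U_s;U_1,\ldots,U_{s-1})$. This can only increase if we replace each $U_s$ by its subfamily, and append the unused variables as a further subfamily. The whole family determines the $\xi_i$, so the result is at most
\[
\sum_{i,h}H(\xi_i^h)-\sum_iH(\xi_i).
\]
Now $H(\xi_i^h)\le H(\xi_i^h\mid h_i)+\log(2F)$, and
\[
\sum_hH(\xi_i^h\mid h_i)=H(\xi_i\mid h_i)\le H(\xi_i).
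\]
This proves the first claim, and the second follows by (E1).
\end{proof}

\begin{lem}\label{lm:coeff}
Given $F,n\in\N$ and $\eta>0$, there is an integer $N=N(F,n,\eta)\ge2n$ such that the following holds in the above setting. If the cyclic group has order at most $T$, then
\[
H(h_1\xi_1+\cdots+h_N\xi_N)\ge H(\xi_1+\cdots+\xi_n)-\eta\log T-O_{F,n,\eta}(1).
\]
\end{lem}

\begin{proof}
Put $\theta=\eta/(2F(F+3))$, $J=\lceil1/\theta\rceil$ and $N=n(F+3)^J$. In this proof, implied constants depend on $F,n,\eta$. After applying an independent uniformly random permutation to the indices, we may assume that the pairs $(\xi_i,h_i)$ are exchangeable. Each time we use Lemma \ref{lm:absorb}, the variables $\mathbf Y,Z_1,Z_2,\ldots$ will be separate, so that $\Delta=O(1)$.

Fix $h$, and let $a(k)=H(\xi_1^h+\cdots+\xi_k^h)\in[0,\log T]$. There is some $k=n(F+3)^j$, with $0\le j<J$, such that
\[
a((F+3)k)\le a(k)+\theta\log T.
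\]
Let $A_1,\ldots,A_{F+3}$ be the sums of the $\xi_i^h$ over the first $F+3$ consecutive blocks of $k$ indices. They are exchangeable and separate, and each has entropy $a(k)$. By \eqref{eq:mono}, any sum of distinct $A_i$ has entropy at most $a(k)+\theta\log T+O(1)$.

Put $t=|h|$. Apply Lemma \ref{lm:absorb} to the $(t+1)$-tuples
\[
\mathbf Y=(A_1,A_2,\ldots,A_2),\qquad\mathbf Z=(A_3,\ldots,A_{t+3}).
\]
Together with \eqref{eq:mono}, this gives
\[
H(A_1+tA_2)\le a(k)+(t+2)\theta\log T+O(1).
\]
To deal with negative $h$, note that
\[
H(A_1+A_3\mid A_1-tA_2)\ge H(A_3\mid A_1,A_2)\ge a(k)-O(1).
\]
The pair $(A_1+A_3,\,A_3+tA_2)$ determines $A_1-tA_2$, so
\[
H(A_1-tA_2)+a(k)\le H(A_1+A_3)+H(A_3+tA_2)+O(1).
\]
For either sign of $h$, we thus have
\[
H(A_1+hA_2)\le a(k)+(F+3)\theta\log T+O(1).
\]

Set $Y^h=\xi_1^h+\cdots+\xi_n^h$ and $Z^h=hA_2$. Multiplication by $h$ is at most $F$-to-one on a cyclic group, so $H(Z^h)\ge a(k)-\log F$. As $n\le k$, we may use \eqref{eq:mono} to replace $A_1$ by $Y^h$ above. Therefore
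\[
H(Y^h+Z^h)-H(Z^h)\le(F+3)\theta\log T+O(1).
\]

Finally, apply Lemma \ref{lm:absorb} to the $2F$-tuples $(Y^h)_h$ and $(Z^h)_h$. Using \eqref{eq:mono} and $\sum_hY^h=\xi_1+\cdots+\xi_n$, we get
\[
H(\xi_1+\cdots+\xi_n)\le H\Big(\sum_hZ^h\Big)+\eta\log T+O(1).
\]
The sum $\sum_hZ^h$ consists of some of the terms of $\sum_{i,h}h\xi_i^h=\sum_ih_i\xi_i$. One more application of \eqref{eq:mono} completes the proof.
\end{proof}

\begin{prp}\label{pr:coset}
There is a constant $C$, depending only on $K$, such that for each $\eta\in(0,1)$ there is $c_\eta>0$ with the following property. Let $T$ be large in terms of $K$ and $\eta$, let $M\in\N$, and let $q\le T$ be coprime to $b$. Then there is a divisor $r$ of $q$ such that
\begin{enumerate}[(a)]
\item $\#K(q)\le T^{C\eta}r^\kappa$, and
\item some coset of $r^{-1}\Z/\Z$ contains at least $rT^{-C\eta}$ points $y$ with $|\phi_M(y)|\ge c_\eta$.
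\end{enumerate}
\end{prp}

\begin{proof}
If $K(q)$ is empty, take $r=1$ and $y=0$. Otherwise, let $\xi_1,\xi_2,\ldots$ be independent and uniform on $K(q)$. Their law is invariant under multiplication by $b$, since this map permutes $K(q)$. The sequence $u_n=H(\xi_1+\cdots+\xi_n)$ is non-decreasing and lies in $[0,\log T]$.

Take $F,c$ from Lemma \ref{lm:bias}. Define $n_0=1$ and $n_{j+1}=N(F,n_j,\eta)$. For some even $j\le2/\eta$, we have $u_{n_{j+2}}-u_{n_j}\le\eta\log T$. Put $n=n_j$ and $N=n_{j+1}$. Then $N$ is bounded in terms of $K$ and $\eta$, and
\[
u_n\le u_N\le u_{2N}\le u_n+\eta\log T.
\]
Apply Theorem \ref{th:pfr} to $\Sigma=\xi_1+\cdots+\xi_N$. It gives a subgroup $V=r^{-1}\Z/\Z$, with $r\mid q$, such that
\begin{equation}\label{eq:V}
H(\Sigma\bmod V)\le C_b\eta\log T,\qquad\log r\le u_n+(C_b+1)\eta\log T.
\end{equation}
By \eqref{eq:sep}, each coset of $V$ contains $O(r^\kappa)$ points of $K$. Hence
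\[
\log\#K(q)=H(\xi_1)\le H(\xi_1\bmod V)+\kappa\log r+O(1).
\]
Since $H(\xi_1\bmod V)\le H(\Sigma\bmod V)$, this proves (a).

Use Lemma \ref{lm:bias} to choose $h_1,\ldots,h_N$ as functions of $\xi_1,\ldots,\xi_N$. Then $Y=\sum_ih_i\xi_i$ always satisfies $|\phi_M(Y)|\ge c^N\ge c_\eta$, where $c_\eta>0$ depends only on $K$ and $\eta$. Lemma \ref{lm:coeff} and \eqref{eq:V} give
\[
H(Y)\ge\log r-(C_b+2)\eta\log T-O_\eta(1).
\]
The variables $\Sigma^h=\sum_i\xi_i^h$ are separate, and $\Sigma=\sum_h\Sigma^h$, while $Y=\sum_hh\Sigma^h$. Applying \eqref{eq:mono} in the quotient group gives
\[
H(Y\bmod V)\le\sum_hH(\Sigma^h\bmod V)\le2FC_b\eta\log T+O_\eta(1).
\]
Thus $H(Y\mid Y\bmod V)\ge\log r-C\eta\log T$, for a suitable $C$ and large $T$. It follows that $Y$ takes at least $rT^{-C\eta}$ values in some coset of $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:structure}]
Let $\eta$ be small in terms of $\eps$ and $K$. We may assume that $T$ is large. Put $k=\lceil\gamma\log T\rceil$, where $\gamma=\gamma(K,\eta)>0$ is so small that $c_\eta^{2k}\ge T^{-\eta}$.

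Zygmund's inequality for lacunary series \cite[Chapter V, Theorem 8.20]{Zyg} states that
\[
\int_0^1|\phi_M(y)|^{2k}\,\mathrm dy\le(C_0k/M)^k,
\]
where $C_0$ is independent of $k$ and $M$. We can therefore choose $M=O_\eta(\log T)$ so that this integral is at most $1/T$. Expand
\[
|\phi_M(y)|^{2k}=\sum_mw(m)e(my).
\]
Then $w\ge0$, $\sum_mw(m)=1$ and $w(0)\le1/T$. Moreover, $w$ is supported on integers $m$ with $|m|\le kb^M=T^{O_\eta(1)}$. Put $W(r)=\sum_{r\mid m}w(m)$. By the divisor bound,
\[
\sum_{r\le T}W(r)\le Tw(0)+\sum_{m\ne0}w(m)\tau(|m|)\ll_\eta T^\eta,
\]
where $\tau$ is the divisor function. Hence the set
\[
\cE_1=\{r\le T:W(r)\ge T^{-(C+1)\eta}\}
\]
has $O_\eta(T^{(C+2)\eta})$ elements.

The sum of $|\phi_M|^{2k}$ over any coset of $r^{-1}\Z/\Z$ is at most $rW(r)$. So part (b) of Proposition \ref{pr:coset} forces $r\in\cE_1$, and part (a) proves the theorem for $q$ coprime to $b$.

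In general, write $q=q_0q_1$, where $q_0$ divides some power $b^n$ and $\gcd(q_1,b)=1$. Multiplication by $b^n$ maps $K(q)$ into $K(q_1)$, and each fibre lies in a coset of $q_0^{-1}\Z/\Z$. By \eqref{eq:sep},
\[
\#K(q)\ll q_0^\kappa\,\#K(q_1)\le T^{C\eta}(q_0r)^\kappa
\]
for some $r\in\cE_1$ dividing $q_1$. There are $(\log T)^{O(1)}$ possible values of $q_0$, so we may take $\cE$ to be the set of all the products $q_0r$.
\end{proof}

\section{Invariant measures with small doubling}\label{sc:pfr}

In this section, we prove Theorem \ref{th:pfr}. All groups are finite and abelian, of order coprime to $b$.

We follow the strategy of \cite{GGMT1,GGMT2}, which is to reduce the Ruzsa distance repeatedly by taking sums and conditioning. The chain rule argument in Lemma \ref{lm:descend} and the array in Lemma \ref{lm:array} are adapted from those papers. Two further difficulties arise here. First, conditioning destroys invariance, so we work with random measures that are invariant in law. Lemma \ref{lm:self} then compares a single draw with two independent draws. Second, we have no torsion relation with which to finish. Its place is taken by a weighted sum over a cube, in \S\ref{sc:cube}.

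\subsection{Random measures}
A \emph{random measure} is a random probability measure $\mu$ on $G$ that takes finitely many values. It is \emph{invariant} if its law is preserved by pushing forward under $x\mapsto bx$ and under $x\mapsto-x$. We write
\[
\bH(\mu)=\E H(\mu),\qquad\bar\sigma(\mu)=\E\,\sigma(\mu),\qquad\bar\rho(\mu,\nu)=\E\,\rho(\mu',\nu'),
\]
where $\mu',\nu'$ are independent copies of $\mu,\nu$. We abbreviate $\bar\rho(\mu,\mu)$ to $\bar\rho(\mu)$. Thus $\bar\sigma(\mu)$ involves one draw of $\mu$, whereas $\bar\rho(\mu)$ involves two. By averaging, $\bar\rho$ satisfies the triangle inequality.

A \emph{sample} from $\mu$ is obtained by drawing independent copies $\mu_1,\mu_2,\ldots$ of $\mu$, and then independent points $X_i$ with laws $\mu_i$. For functions of a sample, $\bH$ and $\bI$ denote entropy and mutual information conditional on all the $\mu_i$. Put
\[
\mu^{(n)}=\mu_1*\cdots*\mu_n,\qquad u_n=u_n(\mu)=\bH(X_1+\cdots+X_n).
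\]
By (E1) and (E2), the sequence $u_n$ is non-decreasing and concave.

Suppose that $\mu$ is invariant. Then
\begin{equation}\label{eq:twist}
\bH(\pm b^{k_1}X_1\pm\cdots\pm b^{k_n}X_n)=u_n
\end{equation}
for all signs and all integers $k_i\ge0$. In particular, $u_2=u_1+\bar\rho(\mu)$. If $c_i\in\Z$ and $t=\sum_i|c_i|\ge1$, then
\begin{equation}\label{eq:dilates}
\bH\Big(\sum_ic_iX_i\Big)\le u_t+t\bar\rho(\mu)\le u_1+2t\bar\rho(\mu).
\end{equation}
To see this, write the sum as $Y_1+\cdots+Y_t$, where each $Y_s$ is some $\pm X_i$. Then apply Lemma \ref{lm:absorb} and (E1), taking $Z_1,\ldots,Z_t$ to be fresh terms of the sample.

Theorem \ref{th:pfr} will follow by iterating the next statement.

\begin{prp}\label{pr:decrement}
There is an integer $J=J(b)\ge2$ such that, for every invariant random measure $\mu$, there is an invariant random measure $\nu$ on the same group with
\[
\bar\rho(\nu)\le(1-1/J)\bar\rho(\mu),\qquad\bar\rho(\mu,\nu)\le J\bar\rho(\mu).
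\]
\end{prp}

\subsection{Tight sequences}
Until the proof of Proposition \ref{pr:decrement} is complete, we suppose that it is false. For each $J\ge2$, choose a counterexample $\lambda$ on a group $G$, and put $\delta=\bar\rho(\lambda)$. Then $\delta>0$, as otherwise $\nu=\lambda$ would do.

All random measures now depend on $J$, and asymptotic notation refers to $J\to\infty$. Sample sizes and coefficients stay fixed in this limit, and the error terms may depend on them. By the choice of $\lambda$, an invariant $\mu$ satisfies
\begin{equation}\label{eq:minimal}
\bar\rho(\mu)\ge\delta-o(\delta)\qquad\text{whenever}\qquad\bar\rho(\lambda,\mu)=O(\delta).
\end{equation}
We call $\mu$ \emph{tight} if it is invariant, $\bar\rho(\lambda,\mu)=O(\delta)$ and $\bar\rho(\mu)=\delta+o(\delta)$. Thus $\lambda$ is tight.

\begin{lem}\label{lm:descend}
Let $\mathbf X=(X_1,\ldots,X_n)$ be a sample from a tight $\mu$. Let $\mathbf Y=P\mathbf X$, where $P\in\mathrm{GL}_n(\Z)$ is fixed. Let $\nu_i$ be the conditional law of $Y_i$ given $Y_1,\ldots,Y_{i-1}$ and $\mu_1,\ldots,\mu_n$. Then each $\nu_i$ is tight.
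\end{lem}

\begin{proof}
Applying $x\mapsto bx$ or $x\mapsto-x$ to all the $X_k$ and $\mu_k$ preserves their joint law, and pushes $\nu_i$ forward by the same map. Hence $\nu_i$ is invariant.

By \eqref{eq:dilates}, we have $\bH(\nu_i)\le u_1+O(\delta)$ for every $i$. Since $\sum_i\bH(\nu_i)=nu_1$, it follows that $\bH(\nu_i)=u_1+O(\delta)$. Using \eqref{eq:dilates} again,
\[
\bH(\nu_i*\mu_{n+1})\le\bH(Y_i+X_{n+1})\le u_1+O(\delta).
\]
So $\bar\rho(\mu,\nu_i)=O(\delta)$, and therefore $\bar\rho(\lambda,\nu_i)=O(\delta)$.

Let $\mathbf X'$ be an independent sample, and let $\mathbf Y'=P\mathbf X'$. The chain rule gives
\[
nu_2=\bH(\mathbf Y+\mathbf Y')\ge\sum_i\bH(Y_i+Y_i'\mid Y_k,Y_k'\text{ for }k<i)=nu_1+\sum_i\bar\rho(\nu_i).
\]
Thus $\sum_i\bar\rho(\nu_i)\le n\delta+o(\delta)$. By \eqref{eq:minimal}, every term equals $\delta+o(\delta)$.
\end{proof}

Take the first row of $P$ to be $(1,\ldots,1)$. We see that if $\mu$ is tight then so is $\mu^{(n)}$, and hence
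\begin{equation}\label{eq:double}
u_{2n}=u_n+\delta+o(\delta)\qquad\text{for each fixed }n.
\end{equation}

\begin{lem}\label{lm:self}
If $\mu$ is tight, then $\bar\sigma(\mu)\ge\delta/96-o(\delta)$.
\end{lem}

\begin{proof}
Let $v_n=\bH(X_1-X_2,\ldots,X_1-X_n)$, so that $v_2=u_1+\delta+o(\delta)$. The conditional law $\nu$ of $X_1$ given $X_1-X_2$ is tight, and $\bH(\nu)=2u_1-v_2$. Therefore
\begin{align*}
v_4&=\bH(X_1-X_2,\,X_3-X_4,\,X_1-X_3)\\
&=2v_2+\bH(\nu)+\bar\rho(\nu)=3u_1+2\delta+o(\delta).
\end{align*}
Conditioning reduces entropy, so $v_4-v_3\le v_3-v_2$. Hence
\[
v_3\ge2u_1+\tfrac32\delta-o(\delta).
\]

For $i=1,2,3$, draw a second point $X_i'$ from the \emph{same} measure $\mu_i$, and put $Z_i=X_i+X_i'$. Writing $\mathbf X$ and $\mathbf Z$ for the triples, we have $\bI(\mathbf X;\mathbf Z)=3\bar\sigma(\mu)$. Consider
\[
\mathbf W=(X_1+X_2',\,X_2+X_3',\,X_3+X_1').
\]
Its coordinates add up to $Z_1+Z_2+Z_3$. Given $\mathbf Z$, it determines all the differences $X_i-X_k$. It follows that
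\[
3u_2=\bH(\mathbf W)\ge\bH(Z_1+Z_2+Z_3)+\bH(\mathbf W\mid\mathbf Z)\ge u_3+v_3-3\bar\sigma(\mu).
\]
Thus every tight $\mu$ satisfies
\[
u_3\le u_1+\tfrac32\delta+3\bar\sigma(\mu)+o(\delta).
\]

We apply this to both $\mu$ and $\mu^{(3)}$. Since
\[
\bar\sigma(\mu^{(3)})=\bI(X_1+X_2+X_3;\,Z_1+Z_2+Z_3)\le3\bar\sigma(\mu),
\]
we obtain $u_9\le u_1+3\delta+12\bar\sigma(\mu)+o(\delta)$. On the other hand, concavity and \eqref{eq:double} give
\[
u_9\ge u_8+\tfrac18(u_{16}-u_8)=u_1+3\delta+\tfrac18\delta+o(\delta).
\]
The lemma follows on comparing these bounds.
\end{proof}

\subsection{A weighted sum over a cube}\label{sc:cube}

\begin{lem}\label{lm:array}
Let $N$ be a power of two, and let $(X_{ij})$ be an $N\times N$ sample from a tight $\mu$. Let $\mathbf R=(R_i)$ be the row sums, $\mathbf C=(C_j)$ the column sums, and $S$ the total sum. Then $\bI(\mathbf R;\mathbf C\mid S)=o(\delta)$.
\end{lem}

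\begin{proof}
Put $\ell=\delta\log_2N$. By \eqref{eq:double},
\[
\bH(\mathbf C\mid S)=Nu_N-u_{N^2}=(N-1)u_1+(N-2)\ell+o(\delta).
\]
For $j<N$, let $\nu_j$ be the conditional law of $X_{1j}$ given $R_1$ and $X_{11},\ldots,X_{1,j-1}$. It is tight by Lemma \ref{lm:descend}, and $\sum_{j<N}\bH(\nu_j)=Nu_1-u_N$.

Given $\mathbf R$ and all the entries in the first $j-1$ columns, the law of $C_j$ is a convolution of $N$ independent copies of $\nu_j$. Using the chain rule, and then \eqref{eq:double} for $\nu_j$, we get
\begin{align*}
\bH(\mathbf C\mid\mathbf R)\ge\sum_{j<N}u_N(\nu_j)
&=Nu_1-u_N+(N-1)\ell+o(\delta)\\
&=(N-1)u_1+(N-2)\ell+o(\delta).
\end{align*}
Since $\mathbf R$ determines $S$, the required mutual information is $\bH(\mathbf C\mid S)-\bH(\mathbf C\mid\mathbf R)$.
\end{proof}

For $k\ge0$, let $\Omega_k=\{0,1\}^{2^k}$ and $N_k=\#\Omega_k$. Write $|\omega|$ for the number of ones in $\omega\in\Omega_k$. Given a sample indexed by $\Omega_k$, put
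\[
S=\sum_{\omega\in\Omega_k}X_\omega,\qquad L=\sum_{\omega\in\Omega_k}|\omega|\,X_\omega.
\]
We shall bound the entropy of $L$ from below and from above.

\begin{lem}\label{lm:lower}
For each fixed $k\ge0$ and every tight $\mu$, we have
\[
\bH(L\mid S)\ge u_{N_k}+\Big(\frac k{192}-2\Big)\delta-o(\delta).
\]
\end{lem}

\begin{proof}
We use induction on $k$. For $k=0$, the left-hand side is $2u_1-u_2=u_2-2\delta+o(\delta)$, as required.

Assume the result for $k$. View a sample indexed by $\Omega_{k+1}=\Omega_k\times\Omega_k$ as a square array. Then $L=A+B$, where
\[
A=\sum_{\omega\in\Omega_k}|\omega|\,R_\omega,\qquad B=\sum_{\omega\in\Omega_k}|\omega|\,C_\omega.
\]
The row sums form a sample from the tight random measure $\mu^{(N_k)}$, and so do the column sums. By the induction hypothesis, both $\bH(A\mid S)$ and $\bH(B\mid S)$ are at least
\[
u_{N_{k+1}}+\Big(\frac k{192}-2\Big)\delta-o(\delta).
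\]
By Lemma \ref{lm:array}, we also have $\bI(A;B\mid S)=o(\delta)$.

Choose $\omega\in\Omega_k$ with $|\omega|=1$. On the entries indexed by $(0,0)$, $(\omega,0)$ and $(0,\omega)$, the linear forms $S$, $L$ and $A$ have coefficients $(1,1,1)$, $(0,1,1)$ and $(0,1,0)$. This matrix has determinant $-1$, so the three forms are the first rows of a matrix in $\mathrm{GL}_{N_{k+1}}(\Z)$. By Lemma \ref{lm:descend}, the conditional law $\nu$ of $A$ given $S$ and $L$ is tight.

We now apply Lemma \ref{lm:self} to $\nu$, and Lemma \ref{lm:bsg} conditionally on $S$ and the sampled measures. This gives
\[
\frac\delta{96}-o(\delta)\le\bar\sigma(\nu)\le2\bH(L\mid S)-\bH(A\mid S)-\bH(B\mid S)+o(\delta),
\]
which is the result for $k+1$.
\end{proof}

The upper bound is where invariance under multiplication by $b$ is used.

\begin{lem}\label{lm:upper}
For each fixed $k\ge0$ and every tight $\mu$, we have
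\[
\bH(L)\le u_{N_k}+\big(2\log_2(2b(k+1))+2\big)\delta+o(\delta).
\]
\end{lem}

\begin{proof}
Write $N=N_k$, and let $t$ be a power of two with $b(k+1)\le t\le2b(k+1)$. Each coefficient $|\omega|\le2^k$ has at most $k+1$ digits in base $b$, so it is a sum of at most $t$ powers of $b$. We can therefore write $L=Y_1+\cdots+Y_t$, where each $Y_s$ is a linear form in the $X_\omega$ whose non-zero coefficients are powers of $b$.

Let each of $Z_1,\ldots,Z_t$ be a sum of $tN$ fresh terms of the sample, with no term used twice. By \eqref{eq:twist}, we have $\bH(Y_s+Z_s)\le u_{(t+1)N}$. Lemma \ref{lm:absorb} and (E1) now give
\[
\bH(L)\le u_{t^2N}+t\big(u_{(t+1)N}-u_{tN}\big).
\]
By \eqref{eq:double}, the first term is $u_N+2\delta\log_2t+o(\delta)$. By concavity, the second is at most $2(u_{tN}-u_{tN/2})=2\delta+o(\delta)$.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Proposition \ref{pr:decrement}]
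Apply Lemmata \ref{lm:lower} and \ref{lm:upper} to $\lambda$. Dividing by $\delta$ and letting $J\to\infty$, we obtain
\[
\frac k{192}-2\le2\log_2(2b(k+1))+2
\]
for every $k$. This is false for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:pfr}]
Let $\lambda_0$ equal the law of $X$ or the law of $-X$, each with probability $1/2$. This is an invariant random measure. By (E3), we have $\rho(X,X)\le2\rho(X,-X)=2\sigma(X)$, so $\bar\rho(\lambda_0)\le2\sigma(X)$.

Iterating Proposition \ref{pr:decrement} gives invariant random measures $\lambda_1,\lambda_2,\ldots$ with
\[
\bar\rho(\lambda_n)\to0,\qquad
\bar\rho(\lambda_0,\lambda_n)\le J\sum_{i<n}\bar\rho(\lambda_i)\le2J^2\sigma(X).
\]
Let $\pi$ be a draw of $\lambda_n$. Invariance under negation gives $\E\,\rho(X,\pi)=\bar\rho(\lambda_0,\lambda_n)$, and the triangle inequality gives $\E\,\rho(\pi,\pi)\le2\bar\rho(\lambda_n)$. By Markov's inequality, some value $\pi_n$ of $\lambda_n$ satisfies both
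\[
\rho(X,\pi_n)\le6J^2\sigma(X)\qquad\text{and}\qquad\rho(\pi_n,\pi_n)\le6\bar\rho(\lambda_n).
\]

As $G$ is finite, a subsequence of $(\pi_n)$ converges. By continuity and (E3), the limit $\pi_\infty$ is uniform on a coset of a subgroup $V$. Then
\[
H(X\bmod V)+\tfrac12\big(\log\#V-H(X)\big)=\rho(X,\pi_\infty)\le6J^2\sigma(X).
\]
We have $H(X\bmod V)\ge0$ and $\log\#V-H(X)\ge-H(X\bmod V)$. Both conclusions therefore hold with $C_b=12J^2$.
\end{proof}

\end{document}
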